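# Summability of multivariate hypergeometric terms is decidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an algorithm that decides whether a hypergeometric term in any number of variables is a sum of differences of hypergeometric terms. This solves the multivariate Gosper problem, which was open already for two variables. The main step is a computable bound for the poles of certificates. It comes from a vanishing theorem for a regular holonomic $\mathcal D$-module on a torus that is uniform over all subtori.

## 1. Introduction

Let $K$ be the algebraic closure of an explicitly given finitely generated field of characteristic zero. Let $x=(x_1,\dots,x_n)$, let $\sigma_i$ be the shift $x_i\mapsto x_i+1$, and put $\Delta_i=\sigma_i-1$. As usual, a *hypergeometric term* $h$ is a formal object given by its compatible shift quotients $\sigma_ih/h\in K(x)^\times$. An element of $K(x)h$ is *summable* if it equals
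$$\Delta_1(r_1h)+\dots+\Delta_n(r_nh)$$
for some *certificates* $r_i\in K(x)$. Dissimilar terms are linearly independent, so nothing is gained by allowing arbitrary hypergeometric terms in place of the $r_ih$.

**Previous results.** Gosper [Go] decided summability for $n=1$. Andrews and Paule [AnP] asked for algorithms that reduce multiple sums to single ones. For $n=2$, Chen, Hou and Mu [CHM] found necessary conditions for summability. For $n\ge2$, decision procedures were known only in the rational case. Chen and Singer [CS] and Hou and Wang [HW] treated two variables, Chen, Du and Fang [CDF] any number, and Chen, Du, Fang and Wang [CDFW] added $q$-shifts and exponential factors. The hypergeometric case is Problem 9 of Chen and Kauers [CK], and is described as open in the 2026 paper [CDFW].

**Theorem 1.** *There is an algorithm which, given $n$, a hypergeometric term $h$ in $n$ variables and $f_1,\dots,f_s\in K(x)$, computes the space of all $c\in K^s$ for which $(\sum c_if_i)h$ is summable, together with certificates.*

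No properness or genericity is assumed. If $h$ is also hypergeometric in a parameter $t$, apply Theorem 1 over $\overline{K(t)}$ to $h,\sigma_th,\dots,\sigma_t^\rho h$. This decides whether $h$ has a telescoper of order at most $\rho$. We obtain a Zeilberger algorithm for multiple sums: it finds a telescoper of **minimal order** whenever one exists, for example for all proper terms [WiZ].

The difficulty is that certificates might need poles along hyperplanes that are not visible in $h$, and there are infinitely many possible directions. Define a *pole bound* $D$ to be a finite sum $\sum m_HH$ with $m_H\ge0$. Here each $H$ is a family of hyperplanes $\{\ell+c_H+k=0\}_{k\in\mathbb Z}$, with $\ell$ a primitive integer linear form and $c_H\in K$. Let $\mathcal P_D\subset K(x)$ consist of the functions with poles only on these hyperplanes, of order at most $m_H$.

**Theorem 2.** *Let $h=\zeta^x\prod_i\Gamma(\ell_i+c_i)^{\pm1}$, with integer linear forms $\ell_i$. One can compute a pole bound $D$ such that every summable element of $K[x]h$ has certificates in $\mathcal P_D$.*

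Both theorems follow from a result on $\mathcal D$-modules. Put $G=\mathbb Z^n$ and $A=K[x]\rtimes G$. The algebraic Mellin transform [LS], given by $z^g=\sigma^{-g}$ and $x_i=z_i\partial/\partial z_i$, identifies $A$ with the ring of differential operators on $\mathbb T=\mathbb G_m^n$. The linear forms in $x$ make up $\mathfrak t=\operatorname{Lie}\mathbb T$. A rational subspace $V\subset\mathfrak t$ is the Lie algebra of a subtorus $\mathbb T_V$ and has an annihilator $G_V\subset G$. For an $A$-module $N$ put
$$N(D)=N\otimes_{K[x]}\mathcal P_D,\qquad Q_V(N)=N\Big/\sum_{g\in G_V}(\sigma^g-1)N .$$
Thus $Q_V(N)$ is the underived restriction of $N$ to $\mathbb T_V$.

**Theorem 3.** *Given a regular holonomic $A$-module $N$, one can compute a pole bound $D$ such that the map*
$$\operatorname{Tor}_j^{\operatorname{Sym}V}(\mathcal F,Q_V(N))\longrightarrow\operatorname{Tor}_j^{\operatorname{Sym}V}(\mathcal F,Q_V(N(D)))$$
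*is zero for all rational subspaces $V$, all $\operatorname{Sym}V$-modules $\mathcal F$ and all $j>0$.*

The point is that one $D$ serves all $V$. Sections 3 and 4 show that the locus where a subtorus is tangent to the singularities of $N$ is small. Section 5 proves vanishing away from such a locus, and Section 6 removes the locus by induction. Section 7 deduces Theorems 1 and 2. The algorithm uses exhaustive searches, and we make no claim of efficiency.

**Sources of ideas.** Theorem 3 is in the spirit of the toric Bertini theorem of Fuchs, Mantova and Zannier [FMZ]. Section 3 uses Ax's method [Ax] together with compactness, as in Zilber's work on atypical intersections (see also [BMZ]). The auxiliary polynomials of Section 4 are of Schneider–Lang type. Step 3 in Section 5 is a Cauchy–Kovalevskaya argument with pole estimates. Lemma 6.1 adapts the construction of perverse truncations [BBD]. The partial fractions by orbits in Section 7 follow [CS, CDF].

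## 2. Conventions and tools

Unadorned tensor products of $A$-modules are over $K[x]$, with diagonal $G$-action. Subtori and their cosets are connected. For a complex $C$, we write $C|_S$ for the derived inverse image $Li^*C$. Thus $R\Gamma_SC=i_+(C|_S)[-\operatorname{codim}S]$.

We use the standard theory of algebraic $\mathcal D$-modules [HTT]. In particular, regular holonomicity is preserved by subquotients, extensions, direct and inverse images, and local cohomology. Under the Mellin transform, an integer linear substitution of variables is the zeroth direct image along a homomorphism of tori. Hence $\otimes$, which is a convolution, also preserves regular holonomicity.

Let $\Gamma=\bigcup_kK[u]\,\Gamma(u-k)$. This module is flat over $K[u]$ and corresponds to the connection $e^{-v}$, where $v=1/z$. Substituting $u=\ell+c$ gives a holonomic $A$-module $\Gamma_{\ell+c}$.

**Lemma 2.1.** *If $\sum\ell_i=0$, then $\zeta^x\bigotimes_i\Gamma_{\ell_i+c_i}$ is regular holonomic. So is every $\mathcal P_D$.*

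*Proof.* The factor $\zeta^x$ acts by a translation of $\mathbb T$. The rest is a zeroth direct image of $\prod v_i^{c_i}e^{-\sum v_i}$ along a homomorphism that kills the diagonal $\mathbb G_m$. The direct image along that diagonal is, up to a Kummer factor, the inverse image under $\sum v_i/v_1$ of the Fourier transform of a Kummer module. This is regular. Finally, $\mathcal P_D$ is a tensor product of modules $(-1)^\ell\,\Gamma_{\ell+c}\otimes\Gamma_{-\ell-c}$. ∎

We need two further theorems; see [WuZ] for an account of both.

**(S)** (Sabbah [Sa].) If $m$ is a section of a holonomic module on a smooth affine variety and $f_1,\dots,f_r$ are regular functions, then $b(s)\,mf^s\in\mathcal D[s]\,mf^{s+1}$ for some product $b$ of degree-one polynomials with integer slopes. The ideal of all $b$ satisfying this relation is defined over $K$, so the constant terms can be specialized into $K$.

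**(G)** (Ginsburg [Gi, Appendix A].) Let $N$ be regular holonomic on the complement of a normal crossing divisor in a smooth variety. Let $\mathcal L\subset j_*N$ be a coherent module over the logarithmic differential operators that extends $N$. Then the characteristic variety of $\mathcal L$ is the closure of that of $N$ in the logarithmic cotangent bundle.

**Effectivity.** Restrictions, direct images, tensor products, localizations and characteristic varieties of holonomic modules are computable [OT, OTW]. Hence so are local cohomology complexes, truncations and cones. Gröbner bases make generic flatness effective.

A closed set that depends on some choices is *bounded* if it belongs to a constructible family computable from the input. A subtorus is *bounded* if it belongs to a computable finite list. By effective elimination theory, closures, components, images, dimensions and tangent spaces are computable in constructible families.

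Finally, *compactness* refers to the following principle. Suppose that every model of a recursively axiomatized first-order theory satisfies some condition from a recursively enumerable list. Then finitely many of the conditions suffice, and a search for a proof finds them.

## 3. Subvarieties in special position

In this section $V\subset\mathfrak t$ may be irrational, and the base field may be any algebraically closed extension of $K$. For an irreducible $Z\subset\mathbb T$ with generic point $p$, define the *transversal dimension*
$$\operatorname{tdim}Z=\dim\,(V+T_pZ)/V .$$
It is the rank on $Z$ of the forms $\omega_\xi=\sum\xi_i\,dz_i/z_i$ for $\xi\in V^\perp$, so it is monotone in $Z$. For reducible sets take the maximum, and put $\operatorname{tdim}\emptyset=-\infty$. If $V$ is rational, $\operatorname{tdim}Z$ is the dimension of the image of $Z$ in $\mathbb T/\mathbb T_V$.

A closed subset $W$ of a coset $X$ is *negligible in $X$* if $\operatorname{tdim}W<\operatorname{tdim}X$. When $X=\mathbb T$ we simply say *negligible*. For a quotient map $\pi:\mathbb T\to\mathbb T/\mathbb T'$, generic smoothness gives
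$$\operatorname{tdim}Z\le\dim\pi(Z)+\max_b\operatorname{tdim}(Z\cap\pi^{-1}b).\tag{1}$$
Let $\operatorname{Sat}_{\mathbb T'}(Z)$ be the closure of the union of those $\mathbb T'$-cosets $X$ in which $X\cap Z$ is not negligible. For rational $V$, taking images in $\mathbb T/\mathbb T_V$ shows that
$$\operatorname{tdim}\operatorname{Sat}_{\mathbb T'}(Z)\le\operatorname{tdim}Z.\tag{2}$$

**Lemma 3.1** (after Ax). *Let $F$ be a field with a set of derivations whose common field of constants $k$ is algebraically closed. Let $V$ be defined over $k$, and let $p\in\mathbb T(F)$ satisfy $\delta\log p\in V\otimes F$ for each derivation $\delta$. Let $Z$ be the Zariski closure of $p$ over $k$, and let $X$ be the smallest coset containing $Z$. Then $\operatorname{tdim}Z=\operatorname{tdim}X$.*

*Proof.* We may assume $X=\mathbb T$, after intersecting $V$ with the tangent space of $X$. The forms $\omega_\xi\in\Omega_{F/k}$, $\xi\in V^\perp$, are closed and vanish on each $\delta$, so their Lie derivatives vanish. Suppose the forms attached to a basis of $V^\perp$ are dependent over $F$. Take a shortest relation, with one coefficient equal to $1$. Applying the Lie derivatives shows that all coefficients are constant. Hence $\omega_\xi=0$ on $Z$ for some $\xi\ne0$.

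Write $\xi=\sum c_ig_i$ with nonzero $g_i\in G$ and with $c_i\in k$ linearly independent over $\mathbb Q$. Taking residues on a normal completion of $Z$, we see that each $z^{g_i}$ has no zeros or poles. So it is constant on $Z$, contradicting $X=\mathbb T$. ∎

**Lemma 3.2.** *Given an irreducible closed $Z\subset\mathbb T$, one can compute a dense open $Z^\circ\subset Z$ such that, for every rational $V$, all nonempty fibres of $Z^\circ\to\mathbb T/\mathbb T_V$ have dimension $\dim Z-\operatorname{tdim}Z$.*

*Proof.* In Lemma 3.1, suppose that $p\in Z$ and that $f$ of the vectors $\delta\log p$ are independent. Then the coset $X=p\mathbb T'$ satisfies $\dim_p(Z\cap p\mathbb T')\ge f+\operatorname{tdim}\mathbb T'$. By compactness, this inequality always holds for some $\mathbb T'$ in a computable finite list.

Apply this to the generic points of the components of the fibres. By semicontinuity, for all $p\in Z$,
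$$\dim_p(Z\cap p\mathbb T_V)\le\max_{\mathbb T'}\bigl(\dim_p(Z\cap p\mathbb T')-\operatorname{tdim}\mathbb T'\bigr).$$
The reverse inequality follows by counting equations. Take $Z^\circ$ on which all the functions $\dim_p(Z\cap p\mathbb T')$ are constant. ∎

**Lemma 3.3.** *Let $Z$ be bounded, with $\operatorname{tdim}Z\le k$. There are bounded closed sets $Z_-,Z_1,\dots,Z_s$ covering $Z$, and bounded subtori $\mathbb T_i$, such that:*

1. *$\operatorname{tdim}Z_-<k$;*
2. *$Z_i$ is $\mathbb T_i$-invariant and $\dim(Z_i/\mathbb T_i)+\operatorname{tdim}\mathbb T_i=k$;*
3. *the sets $Z_i\setminus Z_-$ are disjoint and smooth, and $V\cap T_pZ_i=V\cap\operatorname{Lie}\mathbb T_i$ at each of their points.*

*Proof.* By compactness it is enough to prove existence for each $Z$ and $V$. For irreducible $Y$, let $\mathbb T_Y$ be the largest subtorus with $\operatorname{tdim}(\mathbb T_YY)=\operatorname{tdim}Y$. Equivalently, it is the largest subtorus whose Lie algebra lies in the generic space $V+T_pY$. Put $\hat Y=\overline{\mathbb T_YY}$, so that $\mathbb T_{\hat Y}=\mathbb T_Y$.

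Apply Lemma 3.1 to the generic point $p$ of $\hat Y$, over the algebraic closure of its function field, with the derivations in $V\cap T_p\hat Y$. We find that $p$ is constant modulo a subtorus whose Lie algebra lies in $V+T_p\hat Y$. Hence $p$ is constant modulo $\mathbb T_Y$. Therefore
$$V\cap T_p\hat Y=V\cap\operatorname{Lie}\mathbb T_Y,\qquad\operatorname{tdim}Y=\dim(\hat Y/\mathbb T_Y)+\operatorname{tdim}\mathbb T_Y .$$
By (1), every proper closed $\mathbb T_Y$-invariant subset of $\hat Y$ has smaller transversal dimension.

Suppose an irreducible $Y_0\subset\hat Y$ has $\operatorname{tdim}Y_0=\operatorname{tdim}Y$. Then $\mathbb T_YY_0$ is dense in $\hat Y$, so $\mathbb T_Y\subset\mathbb T_{Y_0}$. It follows that $\mathbb T_{Y_0}Y\subset\hat Y_0$, so $\mathbb T_{Y_0}\subset\mathbb T_Y$. Thus $\hat Y_0=\hat Y$.

Let the $Z_i$ be the distinct sets $\hat Y$, where $Y$ runs over the components of $Z$ with $\operatorname{tdim}Y=k$. By the last paragraph, their pairwise intersections have $\operatorname{tdim}<k$. Let $Z_-$ be the union of these intersections, the other components of $Z$, and the proper invariant subsets of the $Z_i$ on which smoothness or the tangent condition fails. ∎

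## 4. Tangencies are small

A *compactification* $\bar{\mathbb T}$ is a smooth projective toric variety dominating $(\mathbb P^1)^n$. We write $\Pi$ for the divisor $\sum_i(\{z_i=0\}+\{z_i=\infty\})$ on $(\mathbb P^1)^n$ and for all its pullbacks.

Each orbit $O$ in $\bar{\mathbb T}$ is a quotient of $\mathbb T$. For a closed set $\Sigma\subset\bar{\mathbb T}$, let $\Sigma_O\subset\mathbb T$ be the preimage of $\Sigma\cap O$. Call $\Sigma$ *thin* if every $\Sigma_O$ is negligible.

Call a closed conic set $\Lambda\subset\bar{\mathbb T}\times\mathfrak t^*$ *admissible* if, for every orbit $O$, the preimage of $\Lambda\cap(O\times\mathfrak t^*)$ in $\mathbb T\times\mathfrak t^*=T^*\mathbb T$ is isotropic. Admissibility is preserved by finite unions and by pullback to finer compactifications.

**Lemma 4.1.** *(a) The closure of a conic Lagrangian subvariety of $T^*\mathbb T$ is admissible in some compactification.*

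*(b) If $\Lambda$ is admissible, then the closed set*
$$\Sigma(\Lambda,V)=\{p:(p,\xi)\in\Lambda\text{ for some }\xi\in V^\perp\setminus0\}$$
*is thin.*

*Proof.* (a) We follow [Te]. The translates of the projectivized Lagrangian form an orbit in the Hilbert scheme of $(\mathbb P^1)^n\times\mathbb P^{n-1}$. Choose $\bar{\mathbb T}$ mapping to the closure of this orbit. Off the zero section, the preimages in question are then flat limits of translates. In characteristic zero such limits are Lagrangian [Kl].

(b) The form $\sum\xi_i\,dz_i/z_i$ vanishes on every subvariety of a conic isotropic set. So at the generic point of each component of $\Sigma_O$, some nonzero $\xi\in V^\perp$ kills the tangent space. ∎

The next lemma controls orders of contact, including contact at infinity. Put $\delta=t\,d/dt$.

**Lemma 4.2.** *Let $\Sigma\subset\bar{\mathbb T}$ be bounded, with ideal $J$. One can compute an integer $c_1$ and a finite list of subtori with the following property. Let $k\supset K$ be algebraically closed, and let $p\in\mathbb T(k((t)))$ satisfy*
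$$\delta\log p\in V\otimes k((t)),\qquad 0<\gamma:=\operatorname{ord}J(p)<\infty .$$
*Then there are an orbit $O$, a listed $\mathbb T'$ and $b\in(\mathbb T/\mathbb T')(k)$ such that:*

- *$\Sigma_O$ meets the coset $b$ in a set that is not negligible in that coset;*
- *the image of $p$ in $\mathbb T/\mathbb T'$ agrees with $b$ to order at least $\gamma/c_1$.*

*Proof.* Consider all valued differential fields $(F,\nu,\delta)$, with algebraically closed and trivially valued constant field $k$, in which every $f$ satisfies
$$\nu(\delta f)\ge\nu(f),\qquad\nu(f-c)=\nu(\delta f)\text{ for some }c\in k .$$
These are first-order axioms, and $k((t))$ satisfies them. By compactness it suffices to find some $\mathbb T'$ and $c_1$ for each such field and each $\Sigma$, $V$ and $p$.

The set $\{f:m\nu(f)\ge-\gamma\text{ for all }m\ge1\}$ is a valuation ring. Its maximal ideal is $\mathfrak m=\{f:m\nu(f)>\gamma\text{ for some }m\ge1\}$. By the first axiom, $\delta$ descends to the residue field $F'$. By the second, the constant field of $F'$ is $k$.

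Since $J(p)\subset\mathfrak m$, the point $p$ specializes to a point $p'\in\Sigma(F')$, lying in some orbit $O$. Apply Lemma 3.1 to $p'$ in the torus $O$, with the image of $V$. The preimage in $\mathbb T$ of the resulting coset is a coset $b$ of some $\mathbb T'$, and it has the first property. Each character of $\mathbb T/\mathbb T'$ takes congruent values modulo $\mathfrak m$ at $p$ and at $b$. This gives the second property for some $c_1$. ∎

**Proposition 4.3.** *Fix an integer $a$ and a bounded family of closed sets $\Sigma\subset\bar{\mathbb T}$. Suppose $V$ is rational and $\Sigma$ is thin. Then there is a bounded negligible set $W'\supset\Sigma\cap\mathbb T$, depending constructibly on $(\Sigma,V)$, with the following property.*

*Let $S\not\subset W'$ be a coset of $\mathbb T_V$. Let $\tilde S$ be the blow-up of its closure along $J$, with exceptional divisor $E$. There is a smooth projective $\hat S\to\tilde S$, an isomorphism over $S\setminus W'$, in which the complement of $S\setminus W'$ is a divisor $\Theta'$. Moreover there is an ample $\mathbb Q$-divisor $\Xi$, supported on $\Theta'$, with*
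$$\Xi\le\Pi-aE .$$

*Proof.* Index by $i=1,\dots,s$ the pairs $(O,\mathbb T')$ of Lemma 4.2. Let $B_i=\operatorname{Sat}_{\mathbb T'}(\Sigma_O)/\mathbb T'$. By (2), $B_i$ is negligible in $\mathbb T/\mathbb T'$ for the image of $V$.

Fix an integer $\rho>\max(2n,\,2sac_1)$ and put $r=\rho\lambda$, with $\lambda$ to be chosen. Let $\mathcal W_i$ be the space of Laurent polynomials on $\mathbb T/\mathbb T'$, with exponents in $[-\lambda,\lambda]^n$, whose $V$-derivatives of order less than $r$ all vanish on $B_i$.

*The common zero set of $\mathcal W_i$ is negligible for a computable $\lambda$.* Put $n'=\dim\mathbb T/\mathbb T'$. Let $Y$ be a component of $B_i$ and put $k=\operatorname{tdim}Y$, so that $k+\dim Y<n'$. By the constant rank theorem, the vanishing of $V$-derivatives along $Y$ can be tested using $k$ suitable elements of $V$. These derivations preserve exponents. So vanishing to order $2r$ along $Y$ imposes
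$$O(r^k\lambda^{\dim Y})=O(\lambda^{n'-1})$$
linear conditions. The number of coefficients is at least a positive constant times $\lambda^{n'}$. All constants are computable. For large $\lambda$ we therefore get $\Phi\ne0$ whose $V$-derivatives of order at most $r$ all lie in $\mathcal W_i$.

Suppose the common zero set of these derivatives had a non-negligible component. At a general point of it, $V$ and the tangent space would span everything, so $\Phi$ would have multiplicity greater than $r$ there. But the multiplicities of $\Phi$ are at most $2n\lambda<r$. This proves the assertion.

Let $W'$ be the union of $\Sigma\cap\mathbb T$ and the preimages of these zero sets. The product $\mathcal W_1\cdots\mathcal W_s$ defines a linear subsystem of $|s\lambda\Pi|$ without base points on $S\setminus W'$. Choose $\hat S$, by blowing up outside $S\setminus W'$, so that this system is the sum of a fixed divisor $\mathrm{Fix}$ and a free system.

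Let $\nu$ be the valuation of a prime divisor of $\hat S$ with $\nu(E)=\gamma>0$. Completing at $\nu$ turns the generic point of $S$ into a point $p$ as in Lemma 4.2. For some $i$, the image of $p$ is $b\exp\eta$. Here $b\in B_i$, and $\eta$ is a power series of order at least $\gamma/c_1$ with coefficients in the image of $V$. By Taylor's formula, $\nu(\Phi)\ge r\gamma/c_1$ for all $\Phi\in\mathcal W_i$. Hence $\mathrm{Fix}\ge(r/c_1)E$.

Since $\hat S$ arises by blow-ups from the closure of $S$ in $(\mathbb P^1)^n$, there is an effective $\mathbb Q$-divisor $F_0$ on $\Theta'$ with $\Pi/2-F_0$ ample. Put
$$\Xi=\Pi-F_0-\frac{\mathrm{Fix}}{2s\lambda}=\Bigl(\frac\Pi2-F_0\Bigr)+\frac{s\lambda\Pi-\mathrm{Fix}}{2s\lambda}.$$
This is ample plus nef, hence ample. By the choice of $\rho$, it is at most $\Pi-aE$. ∎

## 5. Vanishing outside a negligible set

From now on $V$ is rational. Fix a $\operatorname{Sym}V$-module $\mathcal F$. For a coset $S$ of $\mathbb T_V$, a complex $Q$ of $\mathcal D_S$-modules and a locally closed set $Y\subset S$, put
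$$\mathbf H^j_Y(Q)=H^j\bigl(\mathcal F\otimes^L_{\operatorname{Sym}V}R\Gamma_Y(S,Q)\bigr).$$
These groups satisfy excision and the long exact sequence for supports. The Tor groups of Theorem 3 are the groups $\mathbf H^{-j}_S$ for $S=\mathbb T_V$.

**Proposition 5.1.** *Let $\mathcal C$ be a regular holonomic complex on $\mathbb T\times B$, with $B$ smooth and affine. Let $W$ range over a bounded family of closed subsets of $\mathbb T$. One can compute a pole bound $D$ with the following property.*

*For all $b\in B$, all $V$ and all negligible $W$, there is a bounded negligible $W'\supset W$, depending constructibly on $(b,V,W)$. If $C=\mathcal C|_{\mathbb T\times b}$ has cohomology only in degrees $\ge0$, then*
$$\mathbf H^j_{S\setminus W}(C|_S)\longrightarrow\mathbf H^j_{S\setminus W'}(C(D)|_S)$$
*is zero for all $j<0$, all cosets $S$ of $\mathbb T_V$ and all $\mathcal F$.*

The idea is to translate a cocycle by lattice vectors of size $P$. This gains zeros along $P\Pi$ and costs poles along $O(P)E$. By Proposition 4.3 the gain exceeds the cost. We first measure the cost of translation.

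**Lemma 5.2.** *Let $\mathcal N$ be a holonomic module on $\mathbb T\times B$, with $B$ irreducible. After shrinking $B$, one can compute $D$ and $c_0$ such that each fibre $N=\mathcal N_b$ admits the following data:*

- *a semilinear $G$-action on $K(x)^r$ and an $A$-linear map $\iota:N\to K(x)^r$;*
- *a $K[x]$-submodule $L\supset\iota(N)$ and a $K[x]$-linear map $\kappa:L\to N(D)$ such that $\kappa\iota$ is the natural map;*
- *free submodules $L_{P,0}\subset\dots\subset L_{P,n}$ of $L$, with chosen bases, for each $P\ge1$.*

*These data satisfy:*

*(a) For $i<n$ we have $\sigma_jL_{P,i}\subset L_{P,i+1}$, and $\kappa\sigma_j=\sigma_j\kappa$ on $L_{P,i}$. The matrices of $\sigma_j$ and of the inclusion $L_{P,i}\to L_{P,i+1}$ have degrees bounded independently of $P$.*

*(b) For $m\in N$ and large $P$, all $\iota(\sigma^gm)$ with $g\in[-P,P]^n$ lie in $L_{P,0}$, and their coordinates have degree at most $c_0P$.*

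*Proof.* For a pole bound $D'$, let $R=\bigcup_k\mathcal P_{kD'}$, a localization of $K[x]$. We first show that $\mathcal N\otimes R$ is finitely generated over $\mathcal D(B)\otimes_KR$ for some $D'$.

On $(\mathbb P^1)^n\times B$, take an $\mathcal O$-coherent subsheaf $\mathcal N_0$ that generates $j_*\mathcal N$. The module $j_*\mathcal N[s]z^s$ is the union of the coherent $\mathcal D[s]$-modules $\mathcal D[s]\mathcal N_0(k\Pi)z^s$. By (S), these all become equal once we invert the integer shifts of finitely many degree-one polynomials with integer slopes. The zeroth direct image of $j_*\mathcal N[s]z^s$ on $B$ is $\mathcal N$, with $s=-x$. Proper direct images preserve coherence, which proves the assertion. The same argument over the field $K(B)$ shows that $\mathcal N$ has finite rank over $K(B)(x)$.

For a commutative $K$-algebra $\mathcal O$, every $G$-stable ideal of $\mathcal O\otimes_KR$ is generated by elements of $\mathcal O$; to see this, take iterated differences. So the characteristic variety of $\mathcal N\otimes R$ is the product of $\operatorname{Spec}R$ with a subset of $T^*B$. Because the rank is finite, this subset lies in the zero section over the generic point of $B$. The generic fibre of $\mathcal N\otimes R$ is therefore finitely generated over $K(B)\otimes_KR$.

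Its Fitting ideals are $G$-stable, so it is projective. It is stably free, because a localization of a polynomial ring has $K_0=\mathbb Z$. After shrinking $B$ we have
$$(\mathcal N\otimes R)\oplus(\mathcal O(B)\otimes_KR)^{r'}\cong(\mathcal O(B)\otimes_KR)^r .$$
This defines $\iota$ and an action $\sigma^gv=\rho_g(x)v(x+g)$. Finitely many identities certify such an isomorphism, so a search finds one.

The pole orders of the matrices $\rho_g$ have a computable bound. Consider a hyperplane $\ell=\text{const}$, and choose $u\in G$ with $\ell(u)=1$. For $m>0$, the matrix $\rho_{mu}^{\pm1}$ is a product of shifts of $\rho_u^{\pm1}$ by distinct multiples of $u$. So its pole orders along all hyperplanes of this direction are bounded independently of $m$. In the identity
$$\rho_g(x)\rho_{mu}(x+g)=\rho_{mu}(x)\rho_g(x+mu),$$
the last factor is regular along the given hyperplane for large $m$. This bounds the pole order of $\rho_g$. Hence $\iota$ takes values in $(\mathcal O(B)\otimes_K\mathcal P_{D_0})^r$ for a computable $D_0=\sum m_HH$.

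Choose an integer $c$ larger than the sum of the absolute values of the coefficients of each $\ell$ in $D_0$. Let $q$ be a common denominator of the matrices of the $\sigma_j$. Define
$$a_P=\prod_H\prod_{|k|\le cP}(\ell+c_H+k)^{m_H},\qquad q_0=1,\qquad q_{i+1}=q\,q_i\prod_j\sigma_j(q_i),$$
$$L_{P,i}=(a_{P+i}q_i)^{-1}K[x]^r,\qquad L=q_n^{-1}\mathcal P_{D_0}^r .$$
The quotients $a_{P+1}/a_P$ and $a_{P+1}/\sigma_j(a_P)$ are polynomials of degree independent of $P$. This gives the inclusions and the degree bounds in (a). Assertion (b) holds because $\rho_g$ is a product of at most $nP$ shifts of finitely many fixed matrices, and $\deg a_P=O(P)$.

Finally, write the $\mathcal N\otimes R$-component of the $k$-th basis vector as $m_k\otimes1/q'$. Let $\kappa$ send $(f_k)$ to $\sum m_k\otimes f_k/q'$. The required properties of $\kappa$ follow from finitely many identities on basis vectors and on generators of $\mathcal N$. These hold in $\mathcal N\otimes R$, hence in $\mathcal N(D)$ for some $D$, which a search finds. Enlarge $D$ to allow for the denominators in $L$. All the maps are $\mathcal O(B)$-linear, so they specialize to every fibre. ∎

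### Proof of Proposition 5.1

**Step 1: reduction to a module.** By Noetherian induction we may assume that $B$ is irreducible and may shrink it. So assume the cohomology modules of $\mathcal C$ are flat over $B$. Their formation then commutes with taking fibres.

It suffices to treat a single flat module $\mathcal N$. Indeed, apply that case to the top cohomology module $H^l(C)$, where $l\ge0$. After enlarging $W$ and $D$, a given class of negative degree comes from $\tau^{<l}C(D)$, and we repeat. Write $N=\mathcal N_b$, and take the data of Lemma 5.2.

**Step 2: choice of $W'$.** On an affine toric chart with coordinate ring $\mathcal O$, let $\mathcal D=\mathcal O[x]\subset A$ be the ring of logarithmic operators. Fix generators of $\mathcal N$. Let $\mathcal L\subset N$ be the $\mathcal D$-module they generate, with the order filtration.

Apply (G) and Lemma 4.1(a) to the generic fibre. For a suitable $\bar{\mathbb T}$, the module $\operatorname{gr}\mathcal L$ is killed by a homogeneous ideal $I$ with admissible zero set. Finitely many identities certify this, and a search finds them. After shrinking $B$, the same holds on every fibre. By compactness we can refine $\bar{\mathbb T}$ so that the closures of the conormal varieties of all the sets $W$ are admissible as well.

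Let $\Lambda$ be the union of the zero set of $I$ and the closure of the conormal variety of $W$. Put $\Sigma=\Sigma(\Lambda,V)$, with ideal $J$. This set is bounded and thin. It contains $W$, because $W$ is negligible. The effective Nullstellensatz gives a computable $m$ with
$$J^m\,(x_1,\dots,x_n)^m\subset I+(V)\quad\text{in }\operatorname{gr}\mathcal D.\tag{3}$$
Put $\mu=m+1$, and take $W'$ from Proposition 4.3 with $a=\mu c_0$.

We may assume $S\not\subset W'$, and we use the notation of that proposition. Put $d=\dim S$, $e=n-d$ and $\Theta=\Pi+E$. Then $\tilde S\setminus\Theta=S\setminus\Sigma$.

**Step 3: passage to a formal neighbourhood.** Choose a finite affine cover $(\Omega_a)$ of $\tilde S$. We require each member to map into a toric chart and to lie in a standard chart of the blow-up, on which $E$ has an equation $\varphi\in J$. Below, $\Omega$ denotes an intersection of members.

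A vector field $\theta\in V$ is regular on the closure of $S$ and multiplies monomials by constants. Also $\theta(f/\varphi)=\varphi^{-1}(\theta f-(f/\varphi)\theta\varphi)$. So $\theta$ increases the poles of a section of $\mathcal O(k\Pi+k'E)$ by at most $E$.

Choose a basis $y_1,\dots,y_e$ of a complement of $V$ in $\mathfrak t$. For $\beta\in\mathbb Z^e$ put $\deg\beta=\sum\beta_i$. For $U\subset\{1,\dots,e\}$, let $\mathcal B_U(\Omega)$ be the space of series $f=\sum f_\beta y^\beta$ such that:

- $\beta_i\ge0$ for $i\notin U$;
- the degrees are bounded above, with finitely many terms in each degree;
- for some $k$ and all $\beta$, we have $f_\beta\in\mathcal F\otimes_K H^0(\Omega,\mathcal O(k\Theta-\mu(\deg\beta)E))$.

These spaces are right $A$-modules under
$$f\cdot y_i=y_if,\qquad f\cdot z^g=z^g|_S\,f(y+y(g)),\qquad f\cdot\theta=(\theta_{\mathcal F}-\theta_S)f\quad(\theta\in V).$$
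Here $\theta_{\mathcal F}$ is the action on $\mathcal F$ and $\theta_S$ is differentiation along $S$. Negative powers are expanded by the binomial series. Note that *multiplication by a linear form in $x$ increases the pole bound by at most $\mu E$.*

The module $\mathcal B_\emptyset(\Omega)$ consists of the sections of $\mathcal F\otimes_{\operatorname{Sym}V}\mathcal D_{S\to\mathbb T}$ over the affine set $\Omega\setminus\Theta$. Let $\mathcal B'$ be the quotient of $\mathcal B_{\{1,\dots,e\}}$ in which only the terms with all $\beta_i<0$ are kept. The usual Čech sequence
$$0\to\mathcal B_\emptyset\to\bigoplus_{|U|=1}\mathcal B_U\to\dots\to\mathcal B_{\{1,\dots,e\}}\to\mathcal B'\to0\tag{4}$$
is exact, and has $K$-linear splittings defined monomial by monomial. If $e=0$, we simply have $\mathcal B'=\mathcal B_\emptyset$.

*Claim: $\mathcal B_U(\Omega)\otimes^L_AN=0$ for $U\neq\emptyset$.*

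The ring $A$ is an Ore localization of $\mathcal D$, and $A\otimes_{\mathcal D}\mathcal L=N$. So we may compute with a filtered resolution $F_\bullet\to\mathcal L$ by finite free $\mathcal D$-modules such that $\operatorname{gr}F_\bullet$ resolves $\operatorname{gr}\mathcal L$. Filter $\mathcal B_U\otimes_{\mathcal D}F_\bullet$ using the degree in $y$. Restrict the coefficients of the graded complex to any fixed $\mathcal O(k\Theta+k'E)$. Its homology is then a Tor module against $\operatorname{gr}\mathcal L$, so it is killed by $I$ and by $V$. Some $y_i$ is invertible, so by (3) the homology is killed by $\varphi^m$.

Take a cycle of degree at most $r_0$. Choose $k$ such that, for all $i$, its part of degree $r_0-i$ has poles at most $k\Theta+\mu iE$. Suppose its top part has degree $r_0-i$. That part is the graded boundary of an element with poles at most $k\Theta+(\mu i+m)E$. In the true boundary of this element, the part of degree $r_0-i-l$ involves at most $l$ derivatives along $V$. For $l\ge1$, its poles are therefore at most
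$$k\Theta+(\mu i+m+l)E\le k\Theta+\mu(i+l)E .$$
Subtracting this boundary removes the top part and preserves the bounds. Continuing, we obtain a primitive in $\mathcal B_U\otimes_{\mathcal D}F_\bullet$. This proves the claim.

For a right $A$-module $\mathcal B$, let $G$ act on $\mathcal B\otimes_{K[x]}N$ by $\sigma^g(f\otimes v)=fz^g\otimes\sigma^gv$. If $\mathcal B$ is free, the Koszul complex of the $\sigma_j-1$, placed in degrees $0,\dots,n$, computes $\mathcal B\otimes_A^LN[-n]$. In general we replace each $\mathcal B(\Omega)$ by its bar resolution, which is free, functorial and exact in $\mathcal B$. Let $\mathbf K(\mathcal B,N)$ be the total complex of the resulting Čech–Koszul complex. By the claim, the connecting map of (4) is an isomorphism
$$\partial:H^{d+j}\mathbf K(\mathcal B',N)\ \xrightarrow{\ \sim\ }\ H^{n+j}\mathbf K(\mathcal B_\emptyset,N)=\mathbf H^j_{S\setminus\Sigma}(N|_S).$$
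So the restriction of our class to $S\setminus\Sigma$ is $\partial\alpha$, where $\alpha$ is a cocycle of degree **less than $d$**.

Using $L_{P,i}$ in place of $N$ in Koszul degree $i$ gives a complex $\mathbf K(\mathcal B,L_P)$. It maps to $\mathbf K(\mathcal B,N(D))$ by $\kappa$. Since the $L_{P,i}$ are free, dropping the bar resolution does not change its cohomology.

**Step 4: translation.** The cubical chain complex of $\mathbb R^n$ is the differential graded algebra $K[G]\otimes\bigwedge(s_1,\dots,s_n)$, with $ds_j=\sigma_j-1$. It is a resolution of $K$. It acts on our Koszul complexes, with $s_j$ acting by contraction.

For each $a$, choose $\varepsilon_a\in\{\pm1\}^n$ such that all $z_i^{\varepsilon_{a,i}}$ are regular on $\Omega_a$. Let $\eta_a$ be the vertex $P\varepsilon_a$ of the cube $[-P,P]^n$. The faces of the cube are acyclic. So we can extend $(\eta_a)$ to a Čech cocycle $\eta$ of total degree zero in which $\eta_{a_0\dots a_p}$ is a $p$-chain on the smallest face containing $\eta_{a_0},\dots,\eta_{a_p}$. For every lattice point $g$ of this face, $z^g$ is a section of $\mathcal O(-P\Pi)$ on $\Omega_{a_0}\cap\dots\cap\Omega_{a_p}$.

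The cocycle $\eta$ has augmentation $1$, so $\eta\cup\alpha$ is cohomologous to $\alpha$. Only finitely many elements of $N$ occur in $\alpha$. By Lemma 5.2(b), for large $P$ the map $\iota$ turns $\eta\cup\alpha$ into a cocycle $\alpha_P$ of $\mathbf K(\mathcal B',L_P)$. Its image under $\kappa$ represents the image of $\alpha$ in $\mathbf K(\mathcal B',N(D))$. It remains to show that $\partial\alpha_P$ vanishes on $S\setminus W'$.

Drop the bar resolution. The coordinates of $\alpha_P$ are then sums of terms obtained from finitely many fixed series by multiplying first by some $z^g$ as above, and then by a polynomial of degree at most $c_0P+O(1)$. So, for each fixed $\beta$, their $y^\beta$-coefficients have poles on $\hat S$ at most
$$-P\Pi+\mu c_0PE+O(1)\Theta\ \le\ -P\Xi+O(1)\Theta'.\tag{5}$$

**Step 5: Serre vanishing.** Pull the cover back to $\hat S$ and refine it to an affine cover. Map (4) to the analogous sequence whose coefficients are arbitrary $\mathcal F$-valued functions regular off $\Theta'$. This induces restriction to $S\setminus W'$.

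By Lemma 5.2(a), there is a $c$ independent of $P$ such that the Koszul differential has two properties. It raises the degree in $y$ by at most $c$, and it increases poles by at most $c\Theta'$. Put $r_1=(n+e)c$. The terms with $\deg\beta<-r_1+ic$ in Koszul degree $i$ form a subcomplex. The quotient involves only finitely many $\beta$, independently of $P$.

By (5), the image of $\alpha_P$ in this quotient lies in the Čech complex of a complex of sheaves whose term in degree $i\in[0,n]$ is a direct sum of copies of
$$\mathcal O_{\hat S}\bigl(-P\Xi+(k+ic)\Theta'\bigr).$$
Here $k$ is independent of $P$, and we take $P$ such that $P\Xi$ is integral. Since $\Xi$ is ample, Serre duality and Serre vanishing show that these line bundles have no cohomology in degrees below $d$ when $P$ is large. The degree of $\alpha_P$ is less than $d$, so its image in the quotient is a coboundary.

Hence, over $S\setminus W'$, the cocycle $\alpha_P$ is cohomologous to one all of whose terms have $\deg\beta<-r_1+nc=-ec$. We compute $\partial$ using the monomial splittings of (4) and $e$ applications of the differential. The result has only terms of negative degree. It lies in $\mathcal B_\emptyset$, which consists of polynomials in $y$, so it is zero. ∎

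## 6. Proof of Theorem 3

We first express all the underived restrictions as derived restrictions of finitely many complexes.

**Lemma 6.1.** *Given a regular holonomic complex $C_0$ on $\mathbb T$, one can compute finitely many morphisms $C_0\to C$ of regular holonomic complexes with the following property. For each rational $V$, one of them induces $\tau^{\ge0}(C_0|_S)\cong C|_S$ for all cosets $S$ of $\mathbb T_V$.*

*Proof.* Put $e=\operatorname{codim}V$. Say that $C$ is *good* at an irreducible closed set $Z$ if the local cohomology $H^i_Z(C)$ vanishes at the generic point of $Z$ for $i<e-\operatorname{tdim}Z$.

Suppose $C$ is good at every $Z$. Then $C|_S$ lies in degrees $\ge0$. To see this, take a generic point of the support of the lowest nonzero $H^i_S(C)$. Subvarieties of $S$ have transversal dimension zero, so $i\ge e$.

Next consider replacing $C$ by the cone of
$$M=\tau^{<e-\operatorname{tdim}Z}R\Gamma_ZC\longrightarrow C .$$
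A module supported on $Z$ has $H^i_S=0$ for $i>\operatorname{tdim}Z$, by Grothendieck's vanishing theorem on $\mathbb T/\mathbb T_V$. So $M|_S$ lies in negative degrees, and the replacement does not change $\tau^{\ge0}(C|_S)$. It also does not change $C$ outside $Z$.

Suppose $C$ is good at all irreducible sets not contained in a closed set $F$. Initially $F=\mathbb T$. Choose a component $Z$ of $F$ and make the replacement. Then choose a smooth dense open $Z^\circ\subset Z$ such that:

- $Z^\circ$ misses the other components of $F$ and satisfies Lemma 3.2;
- the cohomology modules of $C|_{Z^\circ}$ are vector bundles.

Let $Z'\subset Z$ be irreducible of codimension $c$ in $Z$, and suppose it meets $Z^\circ$. Then $H^i_{Z'}(C)$ vanishes generically for $i<e-\operatorname{tdim}Z+c$. Lemma 3.2 gives $\operatorname{tdim}Z'\ge\operatorname{tdim}Z-c$, so $C$ is good at $Z'$. Continue with $F\setminus Z^\circ$.

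The process terminates. At each stage it depends on $V$ only through the integer $e-\operatorname{tdim}Z\in[0,n]$. Following all branches gives the finite list. ∎

Put $S=\mathbb T_V$ and fix $j<0$. We prove the following statement.

> $(*)$ Let $N$ be regular holonomic, and let $Z$ be bounded with $\operatorname{tdim}Z\le k$. There are a computable $D$, independent of $V$, $Z$ and $\mathcal F$, and a bounded $Z'$ with $\operatorname{tdim}Z'<k$, such that the image of $\mathbf H^j_{Z\cap S}(Q_V(N))$ in $\mathbf H^j_S(Q_V(N(D)))$ comes from $\mathbf H^j_{Z'\cap S}(Q_V(N(D)))$.

Starting from $Z=\mathbb T$ and $k=n$, we reach empty support after $n+1$ applications of $(*)$. This proves Theorem 3.

To prove $(*)$, take the sets of Lemma 3.3 and enlarge $Z$ to $Z_-\cup\bigcup Z_i$. By property 3 of that lemma, $(Z\setminus Z_-)\cap S$ is a finite disjoint union of open and closed pieces $Y\setminus Z_-$. Here $Y$ is a component of $S\cap X$ for some $\mathbb T_i$-coset $X\subset Z_i$. Consider such a $Y$ for which $X\cap Z_-$ is negligible in $X$.

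Put $V'=V+\operatorname{Lie}\mathbb T_i$ and $S'=\mathbb T_{V'}$. Then $S$ and $X$ meet transversally in $S'$. Applying Lemma 6.1 twice gives morphisms $N\to C'\to C$, from a computable finite list, with
$$C'|_{S'}=Q_{V'}(N),\qquad C|_{S_1}=\tau^{\ge0}(C'|_{S_1})\ \text{ for every coset }S_1\text{ of }S .$$
In particular $C|_S=Q_V(N)$.

Let $Z_{\rm bad}$ be the constructible set of points at which the cone of $C'\to C$ has a nonzero derived fibre. The module $Q_{V'}(N)$ is generically flat over $S'/S$. So $Z_{\rm bad}$ misses the general coset of $S$ in $S'$. Since $X$ surjects onto $S'/S$, the bounded set
$$W_X=(X\cap Z_-)\cup\overline{X\cap Z_{\rm bad}}$$
is negligible in $X$. A holonomic complex whose fibres all vanish is zero. So $C'|_X\to C|_X$ is an isomorphism off $W_X$.

Put $C_X=C'|_X[-\operatorname{codim}_{S'}X]$. This is the extraordinary inverse image of the module $Q_{V'}(N)$, so it lies in degrees $\ge0$. After splitting $\mathbb T\cong\mathbb T_i\times\mathbb T/\mathbb T_i$, it is a fibre of a shift of $C'$.

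Apply Proposition 5.1 on the torus $\mathbb T_i$, with the subspace $V\cap\operatorname{Lie}\mathbb T_i$. It gives a negligible set $W'_X\supset W_X$ in $X$, and a pole bound $D$ whose linear forms lie in $\operatorname{Lie}\mathbb T_i$. Tensoring with such a $\mathcal P_D$ commutes with restriction to $S'$ and to $X$. By base change and Kashiwara's equivalence, the top row of the commutative square
$$\begin{array}{ccc}\mathbf H^j_{Y\setminus W_X}(Q_{V'}(N)|_S)&\longrightarrow&\mathbf H^j_{Y\setminus W'_X}(Q_{V'}(N(D))|_S)\\ \downarrow&&\downarrow\\ \mathbf H^j_{Y\setminus W_X}(Q_V(N))&\longrightarrow&\mathbf H^j_{Y\setminus W'_X}(Q_V(N(D)))\end{array}$$
is the map of Proposition 5.1 for $C_X$ and $Y$, with $\mathcal F$ restricted to $\operatorname{Sym}(V\cap\operatorname{Lie}\mathbb T_i)$. So the top row is zero. The left arrow is an isomorphism. Hence the bottom row is zero.

Only finitely many $\mathbb T_i$, complexes $C'$ and shifts can occur. Let $D$ now be the sum of the corresponding pole bounds. Let $Z'$ be the closure of the union of:

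- $Z_-$ and the sets $\operatorname{Sat}_{\mathbb T_i}(Z_-)$;
- the sets $W'_X$, for all $\mathbb T_i$-cosets $X\subset Z_i$ in which $W_X$ is negligible.

This set is bounded, because $W'_X$ depends constructibly on $X$. By (2), the sets of the first kind have $\operatorname{tdim}<k$. By (1), the union of the second kind has transversal dimension at most $\dim(Z_i/\mathbb T_i)+\operatorname{tdim}\mathbb T_i-1=k-1$.

Every piece $Y$ either lies in $Z'$ or was treated above. So each class in $\mathbf H^j_{Z\cap S}(Q_V(N))$ dies in $\mathbf H^j_{(Z\setminus Z')\cap S}(Q_V(N(D)))$. The long exact sequence for supports gives $(*)$. ∎

## 7. The summation algorithm

### One extra Gamma factor

For a regular holonomic $N$ and an integer linear form $w$, put $N^w=N\otimes\Gamma_w$, with $N^0=N$.

By the Ore–Sato theorem (see [AbP]), every hypergeometric term is a rational multiple of some $\zeta^x\prod\Gamma(\ell_i+c_i)^{\pm1}$. Such a form can be found by search. The terms $1/\Gamma(u)$ and $(-1)^u\Gamma(1-u)$ have the same shift quotients, so we may take all exponents to be $+1$. Put $w=\sum\ell_i$ and
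$$N=(-1)^w\zeta^x\,\Gamma_{-w}\otimes\bigotimes_i\Gamma_{\ell_i+c_i},$$
omitting $\Gamma_{-w}$ if $w=0$. By Lemma 2.1, $N$ is regular holonomic, and
$$K(x)h\cong N^w\otimes K(x).\tag{6}$$

Call a $\operatorname{Sym}V$-module *locally finite* if it is a filtered union of submodules, each of which is a finite-dimensional $K''\otimes_K\operatorname{Sym}V$-module for some field $K''\supset K$.

**Lemma 7.1.** *Let $N$ be regular holonomic and let $D$ be as in Theorem 3. For all $V$ and all locally finite $\mathcal F$, the map*
$$\operatorname{Tor}_1^{\operatorname{Sym}V}(\mathcal F,Q_V(N^w))\to\operatorname{Tor}_1^{\operatorname{Sym}V}(\mathcal F,Q_V(N(D)^w))$$
*is zero.*

*Proof.* We may assume $w\ne0$. If $w\in V$, apply Theorem 3 to $\mathcal F\otimes_{K[w]}\Gamma$, using the flatness of $\Gamma$.

Otherwise put $V'=V+Kw$, and let $v$ generate $G_V/G_{V'}$. Then $Q_V(N^w)$ is the cokernel of $\sigma^v-1$ on $Q'=Q_{V'}(N)\otimes_{K[w]}\Gamma$. We may assume that $\mathcal F$ is finite-dimensional over $K''$.

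We claim that $\sigma^v-1$ is injective on $\mathcal F\otimes_{\operatorname{Sym}V}Q'$. This module is $M\otimes_{K[w]}\Gamma$, where $M=\mathcal F\otimes_{\operatorname{Sym}V}Q_{V'}(N)$ is regular holonomic in one variable over $K''$. An invariant torsion element has a shift-stable nonzero annihilator, so it is zero. An invariant non-torsion element yields a non-torsion $m\in M$ with
$$a(w)\sigma^vm=a'(w)m,\qquad\deg a\ne\deg a' .$$
The cyclic module defined by this equation is an extension of a submodule of $M$ by a holonomic $K''[w]$-torsion module. Such a torsion module is built from Kummer modules, so the cyclic module is regular. This contradicts Fuchs' criterion at $0$ or $\infty$, and proves the claim.

Now apply $\mathcal F\otimes^L_{\operatorname{Sym}V}$ to the two-term complex $\sigma^v-1:Q'\to Q'$. The claim shows that $\operatorname{Tor}_1(\mathcal F,Q')$ surjects onto $\operatorname{Tor}_1(\mathcal F,Q_V(N^w))$. The former group equals $\operatorname{Tor}_1^{\operatorname{Sym}V'}(\mathcal F\otimes_K\Gamma,Q_{V'}(N))$, and Theorem 3 applies. ∎

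### Removing unnecessary poles

Call an inclusion $\mathcal E'\subset\mathcal E''$ of $A$-modules a *step* if $\mathcal E''/\mathcal E'$ is a direct sum of modules
$$\operatorname{Ind}_{G_V}^G\bigl(K[x]\otimes_{\operatorname{Sym}V}\mathcal F\bigr),$$
where each $\mathcal F$ is locally finite and consists of images of $G_V$-invariant elements of $\mathcal E''$. The sum may be infinite, and $V$ may vary. A subscript $G$ denotes coinvariants.

**Lemma 7.2.** *For any step, and for $D$ as in Theorem 3, the kernel of $(N^w\otimes\mathcal E')_G\to(N^w\otimes\mathcal E'')_G$ maps to zero in $(N(D)^w\otimes\mathcal E')_G$.*

*Proof.* Let $\mathcal F''$ be the module of $G_V$-invariant lifts of elements of $\mathcal F$, and put $\mathcal F'=\mathcal F''\cap\mathcal E'$. The step is a pushout of the direct sum of the inclusions induced by $\mathcal F'\subset\mathcal F''$. The functor $(N^w\otimes-)_G$ preserves pushouts and direct sums. So the kernel in question is spanned by the images of the kernels of the maps
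$$\mathcal F'\otimes_{\operatorname{Sym}V}Q_V(N^w)\to\mathcal F''\otimes_{\operatorname{Sym}V}Q_V(N^w).$$
These kernels are images of the Tor groups in Lemma 7.1. ∎

Put $F=K(x_1,\dots,x_{n-1})$. Assign an integer $k_p\ge0$ to each $G$-orbit of irreducible polynomials $p$ involving $x_n$. Let $\mathcal E(k)\subset K(x)$ consist of the functions with a pole of order at most $k_p$ along each such $p$. Thus $\mathcal E(0)=F[x_n]$.

**Lemma 7.3.** *Over any field of characteristic zero, $\mathcal E(k)\subset K(x)$ is a composite of at most $2^{n-1}$ steps, and $K[x]\subset K(x)$ is a composite of at most $2^n-1$ steps.*

*Proof.* We use induction on $n$. The second assertion follows from the first, together with the chain from $K[x_1,\dots,x_{n-1}]$ to $F$ tensored with $K[x_n]$.

For the first assertion, fix $p$. Its stabilizer is $G_V$ for a rational $V$ with $p\in\operatorname{Sym}V$. Put
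$$V_0=\langle x_1,\dots,x_{n-1}\rangle,\qquad K'=\operatorname{Frac}\operatorname{Sym}(V\cap V_0),$$
and choose a rational form $u\in V\setminus V_0$. Choose a rational complement of $V\cap V_0$ in $V_0$, with a basis $y$ dual to a basis of $G_V$. Then $F=K'(y)$. Partial fractions in $x_n$ give
$$K(x)/\mathcal E(k)=\bigoplus_{p\bmod G}\operatorname{Ind}_{G_V}^G\bigl(K'(y)\otimes_{K'}\mathcal F_p\bigr),\qquad\mathcal F_p=K'[u,1/p]\big/p^{-k_p}K'[u].\tag{7}$$

By induction, $0\subset K'[y]\subset K'(y)$ refines to a chain of at most $2^{n-1}$ steps over $K'$ for the group $G_V$. Tensor this chain with $\mathcal F_p$, induce, sum over all orbits, and take preimages in $K(x)$. A summand with data $(V'',\mathcal F)$ becomes one with data $(V+V'',\mathcal F\otimes_{K'}\mathcal F_p)$. The new module is locally finite, and products of invariant lifts are invariant lifts. ∎

Apply Lemma 7.2 to these steps from the top down, replacing $N$ by $N(D)$ each time. We obtain the following.

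**Corollary 7.4.** *Given $N$, one can compute $D$ such that, for $\mathcal E=K[x]$ and for every $\mathcal E=\mathcal E(k)$, an element of $N^w\otimes\mathcal E$ vanishes in $(N^w\otimes K(x))_G$ if and only if it vanishes in $(N(D)^w\otimes\mathcal E)_G$.*

**Proof of Theorem 2.** Under (6) we have $K[x]h\subset N^w\subset\mathcal P_{D_0}h$ for an explicit $D_0$. Apply Corollary 7.4 with $\mathcal E=K[x]$. The certificates can be taken in $\mathcal P_{D_0+D}$. ∎

**Proof of Theorem 1.** We solve a more general problem by induction on $n$:

> Given $K$, a regular holonomic $N$, an integer form $w$, and elements $m_1,\dots,m_s$ of $M=N^w\otimes K(x)$, compute their $K$-linear relations in $M_G$.

For $n=0$ this is linear algebra. For $n\ge1$, make a unimodular change of variables so that $w\in\mathbb Zx_1$.

*First test the polar parts.* Choose $k$, nonzero on only finitely many orbits, and lifts of the $m_i$ to $N^w\otimes\mathcal E(k)$. Let $N_1=N(D)$ be given by Corollary 7.4. Every relation in $M_G$ holds in $(N_1^w\otimes\mathcal E(k))_G$. It therefore holds in
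$$\bigl(N_1^w\otimes\mathcal E(k)/\mathcal E(0)\bigr)_G=\bigoplus_p\Bigl((\mathcal F'_p\otimes_{\operatorname{Sym}V}N_1^w)\otimes_{K'[y]}K'(y)\Bigr)_{G_V}.\tag{8}$$
Here the notation is that of (7), and $\mathcal F'_p=p^{-k_p}K'[u]/K'[u]$ is finite-dimensional over $K'$.

The module $\mathcal F'_p\otimes_{\operatorname{Sym}V}N_1$ is computable and regular holonomic in the variables $y$. Indeed, it is the zeroth direct image along $\mathbb T\to\mathbb T/\mathbb T_V$ of $N_1$ twisted by a connection with constant matrices. If $w\in V$, the factor $\Gamma_w$ does not change its isomorphism class. If $w\notin V$, choose the span of $y$ to contain $w$; the factor is then again of the allowed form.

So each of the finitely many summands of (8) is an instance of our problem in fewer variables, over $\overline{K'}$. Solve these instances. Their solution spaces are defined over $K'$, and we intersect them with $K^s$ by comparing coefficients.

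*Then sum over $x_n$.* Take a basis of the resulting space of combinations. By right exactness of coinvariants, each basis element is congruent, modulo $\sum\Delta_iM$, to the image of an element of $N_1^w\otimes F[x_n]$. Find these elements by enumeration. Let $N_2$ be given by Corollary 7.4 for $N_1$. The relations among the new elements in $M_G$ are exactly their relations in
$$(N_2^w\otimes F[x_n])_G=\bigl(Q_{V_0}(N_2^w)\otimes_{\operatorname{Sym}V_0}F\bigr)_{\mathbb Z^{n-1}} .$$
For $n\ge2$ we have $Q_{V_0}(N_2^w)=Q_{V_0}(N_2)^w$, so this is an instance in $n-1$ variables. For $n=1$ it is a computable finite-dimensional vector space. This completes the induction.

By (6), the general problem contains that of Theorem 1. Once a combination is known to be summable, enumeration finds its certificates. ∎
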